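# All but countably many Cantor measures admit Fourier frames

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Cantor measure with contraction ratio $\rho\in(0,1/2)$ has an orthonormal basis of exponentials only when $1/\rho$ is an even integer. We prove that it has a Fourier frame unless $1/\rho$ is an algebraic integer of odd norm. In particular, for rational $\rho$ it has one exactly when $1/\rho$ is not an odd integer. For every finite digit set in $\mathbb R^d$ and all but countably many strongly separated ratios, we give a necessary and sufficient condition for the self-similar measure to have a Fourier frame.

## 1. Introduction

Write $e(t)=e^{2\pi it}$ and $e_\xi(x)=e(\xi\cdot x)$. A probability measure $\mu$ on $\mathbb R^d$ has a *Fourier frame* if there are a countable set $\Lambda$ and constants $C_1,C_2>0$ such that
$$C_1\|f\|^2\le\sum_{\lambda\in\Lambda}|\langle f,e_\lambda\rangle|^2\le C_2\|f\|^2\qquad(f\in L^2(\mu)).$$
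Every $f$ then has a stable Fourier expansion. The measure is *spectral* if the $e_\lambda$ can be chosen to form an orthonormal basis.

Let $0<\rho<1$, and let $D\subset\mathbb R^d$ have $N\ge2$ elements. The self-similar measure $\mu_{\rho,D}$ is the law of $\sum_{k\ge0}\rho^kx_k$, where the $x_k$ are independent and uniform on $D$. Let $K$ be its support. We call $(\rho,D)$ *strongly separated* if the sets $a+\rho K$, $a\in D$, are disjoint. For $D=\{0,\dots,N-1\}$ we write $\mu_{\rho,N}$, and we put $\mu_\rho=\mu_{\rho,2}$.

### Previous results

Jorgensen and Pedersen [JP] showed that $\mu_{1/4}$ is spectral and that $\mu_{1/3}$ is not. Spectrality has since proved to be rare. Dai [Da] and Dai, He and Lau [DHL] showed that $\mu_{\rho,N}$ is spectral exactly when $1/\rho\in N\mathbb Z$. Wu [Wu] and Liu and Wang [LW] proved the analogue for contractions with alternating signs. Lu [Lu] showed that spectrality forces $1/\rho\in\mathbb Z$ for every $D\subset\mathbb Z$.

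This leaves the question, raised by Strichartz [St] for $\mu_{1/3}$, of whether the remaining measures have Fourier frames. Some specially constructed non-spectral singular measures do [HLL, LaW]. For non-spectral $\mu_{\rho,N}$, however, the results have all been negative.

* De Dios Pont, Liehr and Taylor [PLT] excluded frames for $\mu_{1/b}$ with $b$ odd.
* Independently, Fu, Song and Wang [FSW] excluded them for $\mu_\rho$ when $\rho<1/2$ and a power of $1/\rho$ is an odd integer. Fu and Wang [FW] extended this to $N$ digits.
* Wang and Tang [WT] excluded all $\rho>1/N$, as well as further roots of rational numbers when $N$ is composite.

To my knowledge, no non-spectral $\mu_{\rho,N}$ was known to have a Fourier frame.

### New results

For algebraic $\rho$, let $p$ and $q$ be the absolute values of the leading and constant coefficients of its primitive minimal polynomial in $\mathbb Z[X]$. If $\rho$ is rational, then $\rho=q/p$.

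**Theorem A.** *Let $0<\rho<1/N$. Then $\mu_{\rho,N}$ has a Fourier frame if $\rho$ is transcendental, or if $\rho$ is algebraic and either $q\ge N$ or $N\mid p$.*

*In particular, for $0<\rho<1/2$, the Cantor measure $\mu_\rho$ has a Fourier frame unless $1/\rho$ is an algebraic integer of odd norm.*

Thus $\mu_{2/5}$, $\mu_{3/7}$ and $\mu_{1/\pi}$ have Fourier frames.

A rational power of an algebraic integer of odd norm is an odd integer, and $\mu_{1/2}$ is Lebesgue measure on an interval. Combining Theorem A with [FSW, WT] therefore gives a classification.

**Corollary B.** *Suppose that $\rho\in(0,1)$ is transcendental or that $\rho^n\in\mathbb Q$ for some $n\ge1$. Then $\mu_\rho$ has a Fourier frame if and only if $\rho\le1/2$ and no $\rho^{-m}$, $m\ge1$, is an odd integer.*

For general digits, consider the following condition. Characters are not assumed to be continuous.

> **(Z)** The functions on $D$ with sum zero are spanned by the restrictions of those characters $\chi$ of the group $\langle D\rangle$ that satisfy $\sum_{a\in D}\chi(a)=0$.

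**Theorem C.** *Let $(\rho,D)$ be strongly separated. If $\mu_{\rho,D}$ has a Fourier frame, then (Z) holds. The converse is true in each of the following cases:*

*(a) $\rho$ is transcendental over the field generated by the coordinates of the points of $D$;*

*(b) $D\subset\mathbb Z$, $\rho<1/(1+\operatorname{diam}D)$ is algebraic, and the digits are distinct modulo $q$.*

So for each $D$, either no strongly separated ratio gives a frame, or all but countably many do. Unequal weights never give a frame [DL].

Condition (Z) holds if the digits are rationally independent. Hence Lebesgue almost every strongly separated $(\rho,D)$ gives a Fourier frame.

For $D\subset\mathbb Z$ with $\min D=0$, condition (Z) also holds if all roots of $\sum_{a\in D}z^a$ are simple and unimodular. Indeed, a polynomial with exponents in $D$ that vanishes at these roots is a constant multiple of this one. Thus (Z) holds for $\{0,\dots,N-1\}$ and for the non-tile $\{0,1,2,4,5,6\}$. It fails for $\{0,1,3\}$.

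The method also applies to the alternating-sign measures of [Wu, LW].

**Theorem D.** *Let $r,m\ge1$, and let $\rho\in(0,1/(4rm))$ be transcendental. The equal-weight self-similar measure of the maps $x\mapsto(-1)^{\lfloor j/m\rfloor}\rho(x+j)$, $0\le j<2rm$, has a Fourier frame.*

We do not classify the countable class left over in Theorem A, but we show that both behaviours occur in it.

**Theorem E.** *Let $\beta=1/\rho>2$.*

*(i) If a power of $\beta$ is a quadratic unit, as for $\beta=1+\sqrt2$, then $\mu_\rho$ has no Fourier frame.*

*(ii) If $\beta$ has a real conjugate $\beta'\in(1,\beta)$ with $(\beta-\beta')(\beta'-1)>1$, as for $\beta=4+\sqrt5$, then $\mu_\rho$ has a Fourier frame.*

### Method

Certain discontinuous characters define unimodular functions in $L^2(\mu)$. For transcendental $\rho$, the Walsh functions in $L^2(\mu_\rho)$ are examples. Such a function need not be close to any exponential. We show that its rank-one projection is nevertheless a norm limit of positive combinations of projections onto exponentials (Theorem 3). It is then enough to build frames from these more flexible functions.

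This produces weighted frames. The weights are removed by the following consequence of the solution of the Kadison–Singer problem.

**Sampling theorem** (a special case of Freeman–Speegle [FS]). *Let $(v_j)$ be unit vectors in a separable Hilbert space, and let $c_j\ge0$ satisfy $\sum_jc_j|\langle f,v_j\rangle|^2\asymp\|f\|^2$. Then some sequence of the $v_j$, possibly with repetitions, is a frame.*

No unit vector can be repeated more times than the upper frame bound, so the repetitions can be deleted.

## 2. Translations of the measure

From now on $(\rho,D)$ is strongly separated and $\mu=\mu_{\rho,D}$. Let $\Omega=D^{\{0,1,\dots\}}$, with uniform product measure $\mathbb P$, expectation $\mathbb E$ and shift $\sigma$. Put
$$\pi x=\sum_{k\ge0}\rho^kx_k,\qquad \pi_nx=\sum_{k<n}\rho^kx_k,\qquad A_n=\pi_n\Omega,\qquad\Delta=\bigcup_n(A_n-A_n).$$
There is $\delta>0$ such that
$$|\pi x-\pi y|\ge\delta\rho^k\quad\text{whenever }x_k\ne y_k.\tag{1}$$
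In particular the *level-$n$ pieces* $a+\rho^nK$, $a\in A_n$, are more than $\delta\rho^n$ apart.

We identify $H=L^2(\mu)$ with $L^2(\Omega)$. Writing $x=(a,x')$ with $a\in D^n$ also identifies $H$ with $L^2(D^n)\otimes H$. Let $I_n$ be the identity on $L^2(D^n)$, and let $E_n$ be conditional expectation on the first $n$ digits.

For $u\in H$ put $P_uf=\langle f,u\rangle u$. This operator has kernel $u(x)\overline{u(y)}$.

Write $x\sim y$ if $x_k=y_k$ for all large $k$. The first lemma says that translates of $\mu$ overlap only in the obvious way. See [EKM] for related results.

**Lemma 1.** *Fix $t\in\mathbb R^d$. For almost every $x$, the equation $\pi x-\pi y=t$ implies $y\sim x$.*

*Proof.* By [Hu], $\mu$ is a constant multiple of $\mathcal H^s|_K$, where $\rho^{s}=1/N$. So $\mu$ and its translate $\mu^t$ agree on $K\cap(K+t)$. The Besicovitch density theorem for $\mu+\mu^t$ shows that, at $\mu$-almost every point $z$ of this intersection,
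$$|\mu-\mu^t|(B(z,R))=o(R^s)\qquad(R\to0).\tag{2}$$
Fix such a point $z=\pi x=\pi y+t$, and put
$$t_n=\rho^{-n}(t+\pi_ny-\pi_nx)=\pi\sigma^nx-\pi\sigma^ny\in K-K.$$
By (1), it suffices to show that $t_n\to0$.

Fix $m$ with $\delta\rho^{-m}>\operatorname{diam}K$. Let $Z_n$ be the level-$(n-m)$ piece containing $z$. Let $Z_n'$ be the union of the level-$n$ pieces of $K+t$ that meet $Z_n$. By the choice of $m$, the set $Y_n=Z_n\cup Z'_n$ satisfies $Y_n\cap K=Z_n$ and $Y_n\cap(K+t)=Z_n'$. It lies within $O(\rho^n)$ of $z$.

The map $w\mapsto\rho^{-n}(w-\pi_nx)$ carries $N^n\mu|_{Y_n}$ and $N^n\mu^t|_{Y_n}$ to measures $\mu*\delta_{B_n}$ and $\mu*\delta_{B_n'}$, where $\delta_B$ denotes counting measure on $B$. The sets $B_n$ and $B_n'$ have these properties:

* There are only finitely many possibilities for $B_n$, each contains $0$, and the sets $K+b$, $b\in B_n$, are disjoint.
* The sets $B_n'$ are uniformly bounded and $\delta$-separated, and $t_n\in B_n'$.

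By (2), $\mu*\delta_{B_n}-\mu*\delta_{B_n'}\to0$ in total variation.

Let $t_\infty$ be a limit point of $(t_n)$. Pass to a subsequence along which $t_n\to t_\infty$, $B_n=B$ and $B_n'\to B'$. Then $\mu*\delta_B=\mu*\delta_{B'}$. Since $\hat\mu\neq0$ near the origin and exponential sums are analytic, $B=B'$. Hence $t_\infty\in B\cap(K-K)=\{0\}$. ∎

For $\gamma\in\mathbb R^d$, define $V_\gamma f(x)=f(y)$ if there is $y\sim x$ with $\pi x-\pi y=\gamma$, and $V_\gamma f(x)=0$ otherwise. Changing finitely many digits preserves $\mathbb P$, so $\|V_\gamma\|\le1$. Also $V_\gamma=0$ unless $\gamma\in\Delta$.

We use the weak* topology on operators, given by duality with the trace class. On bounded sets it coincides with the weak operator topology.

**Lemma 2.** *Let $\gamma\in\mathbb R^d$, and let $k,k_n:\Omega^2\to[0,1]$ be continuous. Suppose that*

*(i) $k_n(x,y)=0$ unless $|\pi x-\pi y-\gamma|\le\delta\rho^n/2$;*

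*(ii) $k_n(x,y)=k(\sigma^nx,\sigma^ny)$ whenever $\pi_nx-\pi_ny=\gamma$.*

*Then the integral operators $J_n$ with kernels $N^nk_n$ converge weak\* to $cV_\gamma$, where $c=\iint k\,d\mathbb P\,d\mathbb P$.*

*Proof.* A ball of radius $\delta\rho^n/2$ meets at most one level-$n$ piece. So $\|J_n\|\le1$ by Schur's test.

Consider the open sets $U_m=\{x:\pi_mx-\gamma\in A_m\}$ and $O=\{x:\pi x-\gamma\notin K\}$. By Lemma 1 their union has full measure. It therefore suffices to compute $\lim\langle J_nf,1_C\rangle$ when $f$ depends on finitely many digits and $C$ is a cylinder contained in $O$ or in some $U_m$.

If $C\subset O$, then $\pi C-\gamma$ has positive distance from $K$. So $J_nf=0=V_\gamma f$ on $C$ for large $n$.

If $C\subset U_m$, then (i) and (ii) give, for $x\in C$ and large $n$,
$$J_nf(x)=V_\gamma f(x)\int k(\sigma^nx,y')\,d\mathbb P(y').$$
The function $1_CV_\gamma f$ depends only on the first $n$ digits. By independence, $\langle J_nf,1_C\rangle=c\langle V_\gamma f,1_C\rangle$. ∎

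## 3. Generalized exponentials

Let $\Gamma\subset\mathbb R^d$ be a finitely generated $\mathbb Z[\rho]$-module containing $D$, regarded as a discrete group. In Sections 3–5 we assume:

$(*)$ *Either $\rho$ is transcendental, or $D\subset\mathbb Z$ and $\Gamma=\mathbb Z[\rho]$.*

Call a character $\chi\in\hat\Gamma$ *summable* if $\sum_k\max_{a\in D}|\chi(\rho^ka)-1|<\infty$. It then defines a *generalized exponential*
$$u_\chi(x)=\prod_{k\ge0}\chi(\rho^kx_k).$$
This function is unimodular, and
$$u_\chi(x)\overline{u_\chi(y)}=\chi(\pi x-\pi y)\quad\text{for }x\sim y.\tag{3}$$
Let $\mathcal C_0$ be the cone of finite sums $\sum c_jP_{e_{\xi_j}}$ with $c_j\ge0$ and $\xi_j\in\mathbb R^d$.

**Theorem 3.** *For every summable $\chi$, the projection $P_{u_\chi}$ lies in the operator-norm closure of $\mathcal C_0$.*

Let $\mathcal C$ be the weak* closure of $\mathcal C_0$. If $\phi:\Gamma\to\mathbb C$ is nonzero at only finitely many points of $\Delta$, put
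$$T_\phi=\sum_\gamma\phi(\gamma)V_\gamma,\qquad\text{so that}\qquad T_\phi f(x)=\sum_{y\sim x}\phi(\pi x-\pi y)f(y).$$
Let $\mathcal L$ be the norm closure of the cone $\{T_\phi:\phi\text{ finitely supported and positive definite}\}$.

**Lemma 4.** *We have $\mathcal L\subset\mathcal C$. Moreover, $T_\phi\in\mathcal L$ for every positive definite $\phi$ that is nonzero at only finitely many points of $\Delta$.*

*Proof.* Choose a continuous positive definite $\kappa:\mathbb R^d\to[0,1]$ with $\kappa(0)=1$, supported in $\{|z|\le\delta/2\}$. Let $\phi$ be finitely supported and positive definite, and put
$$\Theta_n(z)=\sum_\gamma\phi(\gamma)\,\kappa\big(\rho^{-n}(z-\gamma)\big).\tag{4}$$
Then $\Theta_n=\int e_\xi\,d\nu_n(\xi)$, where $\nu_n$ is the Bochner measure of $\kappa(\rho^{-n}\cdot)$ multiplied by $\sum_\gamma\phi(\gamma)\overline{e_\xi(\gamma)}\ge0$.

The operator with kernel $N^n\Theta_n(\pi x-\pi y)$ is therefore $N^n\int P_{e_\xi}\,d\nu_n$, which lies in $\mathcal C$. By Lemma 2 it converges weak* to $cT_\phi$, where $c=\iint\kappa(\pi x-\pi y)>0$. Hence $\mathcal L\subset\mathcal C$.

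For the second statement, take a Følner sequence $(F_j)$ in $\Gamma$. Multiply $\phi$ by the functions $\#(F_j\cap(F_j+\gamma))/\#F_j$. These are finitely supported and positive definite, and they tend to $1$ pointwise. Only finitely many $V_\gamma$ are involved, so the corresponding operators converge to $T_\phi$ in norm. ∎

Put $\Delta^-=\bigcup_n\rho^{-n}(A_n-A_n)$. For algebraic $\rho$, let $\mathbb K=\mathbb Q(\rho)$. Let $\Sigma_+$ and $\Sigma_-$ be the finite sets of places of $\mathbb K$ at which $|\rho|_v>1$ and $|\rho|_v<1$, respectively.

**Lemma 5.** *On the $\mathbb Q(\rho)$-span of $\Gamma$ there is a positive definite function $\psi$, with values in $[0,1]$ and $\psi(0)=1$, such that*

*(a) $\inf_{\Delta^-}\psi>0$;*

*(b) $\psi(\rho^{-n}\gamma)\to1$ for every $\gamma\in\Gamma$;*

*(c) the set $\Delta_0=\{\gamma\in\Delta:\psi(\gamma+b)\ne0\text{ for some }b\in\Delta^-\}$ is finite.*

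*Proof.* Suppose first that $\rho$ is transcendental. Choose a basis of the span in which $\Gamma$ has coordinates in $\mathbb Z[\rho]$. Let $h$ bound the degrees of the coordinates of the digits. Let $\psi$ be the indicator of the subgroup of vectors whose coordinates, as rational functions of $\rho$, have degree at most $h$.

This subgroup contains $\Delta^-$, which gives (a), and (b) is clear. The coordinates of elements of $\Delta$ are polynomials with uniformly bounded integer coefficients. Those of elements of $\Delta_0$ also have degree at most $h$, which gives (c).

Now suppose that $\rho$ is algebraic and $D\subset\mathbb Z$. Embed $\mathbb K$ diagonally in $\mathbb A=\prod_{v\in\Sigma_+}\mathbb K_v$. In $\mathbb A$ we have $\rho^{-n}\to0$, and $\Delta^-$ is bounded. Take a bounded open set $U$ containing the closure of $\Delta^-$, and put $\psi=1_U*1_{-U}/|U|$. Then (a) and (b) hold, and $\Delta_0$ is bounded in $\mathbb A$. To prove (c) we distinguish two cases.

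*No conjugate of $\rho$ is unimodular.* Then $\Delta$ is integral at the finite places outside $\Sigma_+$ and bounded at the infinite places outside $\Sigma_+$. So $\Delta_0$ lies in a fractional ideal and is bounded at all infinite places. It is therefore finite.

*Some conjugate $z$ is unimodular.* Then $1/z=\bar z$ is also a conjugate, so the minimal polynomial is reciprocal. Hence there is an embedding $\iota$ with $\iota(\rho)=1/\rho$, and it defines a place in $\Sigma_+$. Let $\gamma=\sum_{k\le m}\rho^k(x_k-y_k)$ with $x_m\ne y_m$. Applying (1) to the reversed words gives $|\iota(\gamma)|\ge\delta\rho^{-m}$. So $m$ is bounded for $\gamma\in\Delta_0$. ∎

*Proof of Theorem 3.* Let $\phi_n(\gamma)=N^{-n}\psi(\rho^{-n}\gamma)$. This function is positive definite. On $\Delta$ it vanishes outside the finite set $A_n-A_n+\rho^n\Delta_0$. Separating the first $n$ digits gives
$$T_{\phi_n}=\sum_{\gamma\in\Delta_0}Q_{n,\gamma}\otimes V_\gamma,$$
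where $Q_{n,\gamma}$ acts on the probability space $D^n$ with kernel
$$\psi\big(\rho^{-n}(\pi_na-\pi_nb)+\gamma\big)\in[0,1].$$
Thus $\|T_{\phi_n}\|\le\#\Delta_0$. The term $\gamma=0$ shows that $c_n:=\langle T_{\phi_n}1,1\rangle\ge\inf_{\Delta^-}\psi>0$.

Let $f$ and $g$ depend on the first $m$ digits. Positive definiteness gives $|\psi(z+w)-\psi(z)|^2\le2-2\psi(w)$. By (b), each kernel above is therefore uniformly within $o(1)$ of a kernel that does not depend on the first $m$ digits of $a$ and $b$. Hence
$$\langle T_{\phi_n}f,g\rangle=c_n\,\mathbb Ef\,\overline{\mathbb Eg}+o(1).$$
So $c_n^{-1}T_{\phi_n}\to P_1$ weak*.

Let $M$ be multiplication by $u_\chi$. By (3),
$$c_n^{-1}T_{\chi\phi_n}=c_n^{-1}MT_{\phi_n}M^*\longrightarrow MP_1M^*=P_{u_\chi}.$$
Each $\chi\phi_n$ is positive definite, so $P_{u_\chi}\in\mathcal C$ by Lemma 4.

Finally, $P_{u_\chi}$ and all elements of $\mathcal C_0$ are compact, and the dual of the compact operators is the trace class. So $P_{u_\chi}$ lies in the weak closure of the convex set $\mathcal C_0$ within the compact operators. By Hahn–Banach, this is the norm closure. ∎

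The last step is the convexity argument familiar from quasicentral approximate units [Ar].

Let $\mathcal F$ be the norm closure of the set of bounded operators of the form $\sum_{j=1}^\infty c_jP_{e_{\xi_j}}$, with $c_j\ge0$. Infinite sums of positive operators are always understood in the strong topology. We use three properties of this closed convex cone.

* **(F1)** It contains every $P_{u_\chi}$, by Theorem 3. Hence it contains integrals of continuous families of these projections against finite positive measures.
* **(F2)** It is closed under bounded countable sums. To see this, approximate the $j$th term within $\varepsilon2^{-j}$.
* **(F3)** If it contains an invertible operator, then $\mu$ has a Fourier frame. Indeed, invertibility is an open condition, so the sampling theorem applies.

This already proves the transcendental case of Theorem A. In that case the values $\chi(\rho^k)$ can be prescribed freely. So the functions $\prod_{k<n}e(j_kx_k/N)$ are generalized exponentials. They form an orthonormal basis, and hence $I\in\mathcal F$.

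## 4. Frames of wavelet type

For $g\in H$ with mean zero, put
$$\|g\|_*=\sum_{j\ge0}\|(E_{j+1}-E_j)g\|,\qquad W(f,g)=\Big(\sum_{n\ge0}\langle(I_n\otimes P_g)f,f\rangle\Big)^{1/2}.$$

**Lemma 6.** *We have $W(f,g)\le\|g\|_*\|f\|$.*

*Moreover, let $\mathcal U$ be a set of mean-zero functions of finite $\|\cdot\|_*$-norm. Suppose that its $\|\cdot\|_*$-closed span contains all mean-zero functions of $x_0$. Then there are $u_1,\dots,u_L\in\mathcal U$ such that*
$$P_1+\sum_{l=1}^L\sum_{n\ge0}I_n\otimes P_{u_l}\tag{5}$$
*is bounded and invertible.*

*Proof.* The quantity $W(f,g)$ is the Hilbert norm of a sequence that depends conjugate-linearly on $g$. So it satisfies the triangle inequality in $g$.

If $g$ is in the range of $E_{j+1}-E_j$, then $I_n\otimes P_g\le\|g\|^2(E_{n+j+1}-E_{n+j})$. Hence $W(f,g)\le\|g\|\|f\|$ for such $g$. Summing over $j$ proves the first claim.

Let $h_1,\dots,h_{N-1}$ be an orthonormal basis of the mean-zero functions of $x_0$. Then $\sum_iI_n\otimes P_{h_i}=E_{n+1}-E_n$, so
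$$|\mathbb Ef|^2+\sum_iW(f,h_i)^2=\|f\|^2.$$
Choose linear combinations $g_i$ of finitely many $u_1,\dots,u_L\in\mathcal U$ with $\sum_i\|g_i-h_i\|_*^2\le1/4$. The triangle inequality gives
$$|\mathbb Ef|^2+\sum_iW(f,g_i)^2\ge\|f\|^2/4.$$
Since $W(f,g_i)^2\le C\sum_lW(f,u_l)^2$, the operator (5) is bounded below. It is bounded above by the first claim. ∎

**Lemma 7.** *If the digits are distinct modulo $\rho\Gamma$, then $I_n\otimes P_{u_\chi}\in\mathcal F$ for all $n$ and all summable $\chi$.*

*Proof.* Extend the character $\rho^n\gamma\mapsto\chi(\gamma)$ of $\rho^n\Gamma$ to a character $\tilde\chi$ of $\Gamma$. For every character $\eta$ of $\Gamma/\rho^n\Gamma$, the product $\tilde\chi\eta$ is summable, and
$$u_{\tilde\chi\eta}(a,x')=(\tilde\chi\eta)(\pi_na)\,u_\chi(x').$$
Looking at the first differing digit shows that the points $\pi_na$, $a\in D^n$, are distinct modulo $\rho^n\Gamma$. Averaging over $\eta$ with Haar measure therefore gives
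$$N^n\int P_{u_{\tilde\chi\eta}}\,d\eta=I_n\otimes P_{u_\chi}.$$
Now use (F1). ∎

Lemmas 6 and 7, with (F2) and (F3), give the following criterion.

**Proposition 8.** *Suppose that the digits are distinct modulo $\rho\Gamma$, and that some set $\mathcal U$ of generalized exponentials satisfies the hypothesis of Lemma 6. Then $\mu$ has a Fourier frame.*

### Sufficiency in Theorem C

(a) Let $\Gamma=\sum_{k\ge0}\rho^k\langle D\rangle$. By transcendence the sum is direct, so $\Gamma/\rho\Gamma=\langle D\rangle$. A character $\chi$ of this quotient is summable, and $u_\chi(x)=\chi(x_0)$. So (Z) gives the hypothesis of Proposition 8.

(b) By Gauss's lemma, $\Gamma/\rho\Gamma=\mathbb Z/q\mathbb Z$. So the digits are distinct modulo $\rho\Gamma$. Let
$$\mathcal U=\Big\{e_\xi:\sum_{a\in D}e(\xi a)=0\Big\}.$$
These functions have mean zero. Also $\|e_\xi\|_*\le C|\xi|$, because $\|e_\xi-E_je_\xi\|\le2\pi|\xi|\rho^j\operatorname{diam}K$.

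Let $e_\theta\in\mathcal U$. Since $\operatorname{diam}(\rho K)<1$, there is a smooth $1$-periodic function $F$ that equals $e_{-\theta}$ on $\rho K$. Then
$$e(\theta x_0)=e_\theta(\pi x)F(\pi x)=\sum_{l\in\mathbb Z}\hat F(l)\,e_{\theta+l}(\pi x).$$
Each $e_{\theta+l}$ lies in $\mathcal U$, and the series converges in $\|\cdot\|_*$. By (Z), the functions $e(\theta x_0)$ span the mean-zero functions of $x_0$. So Proposition 8 applies. ∎

Taking $D=\{0,\dots,N-1\}$ proves the case $q\ge N$ of Theorem A.

### Proof of Theorem D

Put $M=2rm-1$ and $D'=\{0,\dots,m-1\}\oplus2m\{0,\dots,r-1\}$. Then $D'\oplus\{0,m\}=\{0,\dots,M\}$. By [LW, Proposition 2.14], the measure is a dilate of $\mu_{\rho,D}$, where
$$D=D'\oplus\{0,m\rho-M\}.$$
Distinct digits are at least $1-\rho$ apart, while $\operatorname{diam}(\rho K)<\frac{4rm-3}{4rm-1}<1-\rho$. So $(\rho,D)$ is strongly separated.

Take $\Gamma=\mathbb Z[\rho]$. Write $x_k=d_k+\epsilon_k(m\rho-M)$ with $d_k\in D'$ and $\epsilon_k\in\{0,1\}$. Then $\pi x=\sum\rho^ky_k$, where
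$$y_0=d_0-M\epsilon_0,\qquad y_k=d_k-M\epsilon_k+m\epsilon_{k-1}\quad(k\ge1).$$
The integer $y_0$ determines $x_0$, so the digits are distinct modulo $\rho\Gamma$. Every function $e(\sum_{k\le L}\theta_ky_k)$ is a generalized exponential. Let $\mathcal U$ consist of those with mean zero.

The polynomial of $D'$ divides $z^{M+1}-1$, so $D'$ satisfies (Z). Hence the mean-zero functions of $x_0$ are spanned by functions of the following two types.

*Type 1: $(-1)^{\epsilon_0}g(d_0)$.* This extends to an $M$-antiperiodic function of $y_0\in\mathbb Z$. It is therefore a linear combination of the functions $e(\theta y_0)$ with $e(M\theta)=-1$, and these lie in $\mathcal U$.

*Type 2: $e(\theta d_0)=e(\theta y_0)e(M\theta\epsilon_0)$, where $\sum_{a\in D'}e(\theta a)=0$.* For $k\ge1$ we have $y_k+M\epsilon_k=d_k+m\epsilon_{k-1}\in[0,M]$. So a nonzero $y_k$ determines $\epsilon_k$, and the pair $(y_k,\epsilon_k)$ determines $\epsilon_{k-1}$. Thus $\epsilon_0$ is a function of $y_1,\dots,y_L$ outside the event $Z_L=\{y_1=\dots=y_L=0\}$.

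It follows that $e(\theta d_0)(1-1_{Z_L})$ is a linear combination of functions $e(\theta y_0+\sum_{k=1}^L\theta_ky_k)$. Averaging over $d_0$ shows that these lie in $\mathcal U$.

Given $\epsilon_{k-1}$, the integer $y_k$ determines $x_k$. Hence $\mathbb P(Z_L)\le2^{-L}$, and
$$\|e(\theta d_0)1_{Z_L}\|_*\le(L+1)2^{-L/2}\to0.$$
So Proposition 8 applies. ∎

### Proof of Theorem E(ii)

Put $\ell_n(x)=\sum_{k\ge0}x_k(\beta^{n-k}-\beta'^{\,n-k})$. Galois conjugation is additive and $\beta'>1$, so each $e(t\ell_n)$, $t\in\mathbb R$, is a generalized exponential.

We have $\ell_n(a,x')=c(a)+\ell_0(x')$, where $c(a)=\sum_{i=1}^na_{n-i}(\beta^i-\beta'^{\,i})$. The numbers $\beta^i-\beta'^{\,i}$ at least double at each step. So the values $c(a)$ for distinct words differ by at least $\beta-\beta'$. The oscillation of $\ell_0$ is at most $1/(\beta'-1)$. Hence
$$|\ell_n(x)-\ell_n(y)|\ge s_0:=\beta-\beta'-\frac1{\beta'-1}>0$$
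unless $x$ and $y$ share their first $n$ digits.

Choose a Schwartz probability density $w$ with $w(0)>0$ and $\operatorname{supp}\hat w\subset(-s_0,s_0)$. For $\xi\in\mathbb Z+\frac12$ put $g_{\xi,t}=e_\xi\, e(t\ell_0)$. Comparing kernels gives
$$I_n\otimes\int P_{g_{\xi,t}}\,w(t)\,dt=2^n\int P_{e_{\beta^n\xi}\,e(t\ell_n)}\,w(t)\,dt\in\mathcal F.$$
Since $\ell_0$ does not depend on $x_0$, each $g_{\xi,t}$ has mean zero. Also $\|g_{\xi,t}-E_jg_{\xi,t}\|\le C_\xi(1+|t|)\beta'^{-j}$. Hence $\|g_{\xi,t}\|_*\le C_\xi'(1+|t|)$, and $t\mapsto g_{\xi,t}$ is $\|\cdot\|_*$-continuous.

The approximation argument for Theorem C(b) did not use the congruence hypothesis. With Lemma 6, it gives $\xi_1,\dots,\xi_L\in\mathbb Z+\frac12$ for which (5) is invertible when $u_l=g_{\xi_l,0}$.

Now take $u_l=g_{\xi_l,t}$. By Lemma 6, the operator (5) is uniformly bounded below for small $t$, and it has norm $O(1+t^2)$ for all $t$. Its average against $w$ is therefore bounded and invertible. This average lies in $\mathcal F$ by (F2), so (F3) applies. ∎

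## 5. The case $N\mid p$ of Theorem A

Let $D=\{0,\dots,N-1\}$ and $N\mid p$. If $\rho$ has a unimodular conjugate, then its minimal polynomial is reciprocal, so $q=p\ge N$. That case has been treated. We therefore assume that no conjugate is unimodular, and we prove that $I\in\mathcal F$.

Let $\mathcal L^\sigma$ be the set of bounded countable sums of elements of $\mathcal L$. The plan is to split off from any element of $\mathcal L^\sigma$ a fixed proportion that lies in $\mathcal F$, and then to iterate.

**Step 1: a tree of projections.** Let $\Gamma_n=\mathbb Z+\mathbb Z\rho+\dots+\mathbb Z\rho^{n-1}$. By Gauss's lemma, $j\rho^n\in\Gamma_n$ with $j\in\mathbb Z$ implies $p\mid j$. This has two consequences.

* For $x\sim y$, we have $\pi x-\pi y\in\Gamma_n$ if and only if $\sigma^nx=\sigma^ny$. To see this, consider the last differing digit.
* There is a character $\eta_n$ of $\Gamma$ that is trivial on $\Gamma_n$ and satisfies $\eta_n(\rho^n)=e(1/N)$.

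For $\chi\in\hat\Gamma$, put $\chi_n=\chi\circ\pi_n\in L^2(D^n)$ and $G_{\chi,n}=P_{\chi_n}\otimes I$. By the first consequence, $G_{\chi,n}=T_\phi$ for $\phi=N^{-n}\chi1_{\Gamma_n}$. So $G_{\chi,n}\in\mathcal L$ by Lemma 4.

The functions $a\mapsto\chi(\rho^na)e(ja/N)$, $0\le j<N$, form an orthonormal basis of $L^2(D)$. Hence $G_{\chi,n}=\sum_{j=0}^{N-1}G_{\chi\eta_n^j,\,n+1}$.

If $\chi$ is summable, then $G_{\chi,n}\to P_{u_\chi}$ strongly. This is clear for $\chi=1$, and the general case follows from (3). Therefore
$$G_{\chi,n}=P_{u_\chi}+\sum_{k\ge n}\sum_{j=1}^{N-1}G_{\chi\eta_k^j,\,k+1}.\tag{6}$$
This is the tree structure that underlies the spectra of $\mu_{1/4}$ [DHS].

**Step 2: splitting off a fixed proportion.** We claim that there is $c\in(0,1]$ with the following property. For every finitely supported positive definite $\phi$ and all large $n$,
$$T_\phi\in S_n+\mathcal L^\sigma,\qquad\text{where }S_n\in\mathcal F\text{ and }S_n\to cT_\phi\text{ weak*}.\tag{7}$$

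Embed $\mathbb K$ diagonally in $\mathbb B=\prod_{v\in\Sigma_-}\mathbb K_v$. One factor of $\mathbb B$ is the given real place. Let $\tilde\pi x=\sum\rho^kx_k\in\mathbb B$. Every continuous character $\chi$ of $\mathbb B$ restricts to a summable character of $\Gamma$, and $u_\chi=\chi\circ\tilde\pi$.

Let $C=1+\sup\{|b|_v:b\in\Delta^-,\ v\in\Sigma_+\}$. All places outside $\Sigma_+\cup\Sigma_-$ are finite, and $\mathbb Z[\rho,\rho^{-1}]$ is integral at them. By the product formula, there is $\varepsilon_0\in(0,\delta/2]$ such that no nonzero $\alpha\in\mathbb Z[\rho,\rho^{-1}]$ satisfies both
$$|\alpha|_v\le C\ \ (v\in\Sigma_+)\qquad\text{and}\qquad|\alpha|_v\le\varepsilon_0\ \ (v\in\Sigma_-).$$
Fix a continuous positive definite $\kappa:\mathbb B\to[0,1]$ with $\kappa(0)=1$, supported where all $|z|_v\le\varepsilon_0$. Put $c=\iint\kappa(\tilde\pi x-\tilde\pi y)>0$.

Given $\phi$, define $\Theta_n$ on $\mathbb B$ by (4). As before, $\Theta_n=\int\chi\,d\nu_n(\chi)$ for a finite positive measure $\nu_n$ on $\hat{\mathbb B}$.

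Take $n$ so large that every $\gamma\in\operatorname{supp}\phi$ lies in $\Gamma_n$ and satisfies $|\rho^{-n}\gamma|_v\le1$ for $v\in\Sigma_+$. Let $z\in A_n-A_n$. By the choice of $\varepsilon_0$, applied to $\alpha=\rho^{-n}(z-\gamma)$, only the term $\gamma=z$ can contribute to (4). Thus $\Theta_n=\phi$ on $A_n-A_n$. It follows that
$$T_\phi f(a,x')=\sum_{b\in D^n}\Theta_n(\pi_na-\pi_nb)f(b,x'),$$
that is, $T_\phi=N^n\int G_{\chi,n}\,d\nu_n(\chi)$.

Substituting (6) gives $T_\phi\in S_n+\mathcal L^\sigma$, where $S_n=N^n\int P_{u_\chi}\,d\nu_n$ lies in $\mathcal F$ by (F1). The kernel of $S_n$ is $N^n\Theta_n(\tilde\pi x-\tilde\pi y)$. Lemma 2, applied to each term of (4), gives $S_n\to cT_\phi$. This proves (7).

**Step 3: iteration.** Fix an orthonormal basis $(f_i)_{i\ge1}$ of $H$, and put $\tau(G)=\sum_i2^{-i}\langle Gf_i,f_i\rangle$.

Let $G\in\mathcal L^\sigma$ and $\varepsilon>0$. Truncating the series for $G$ and approximating the partial sum, we can write $G=T_\phi+G''+R$. Here $\phi$ is finitely supported and positive definite, $G''\in\mathcal L^\sigma$, $\tau(G'')\le\varepsilon$ and $\|R\|\le\varepsilon$. Applying (7) with $n$ large gives
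$$G=S+G'+R,\qquad S\in\mathcal F,\quad G'\in\mathcal L^\sigma,\quad\tau(G')\le(1-c)\tau(G)+3\varepsilon.$$
Start from $I=V_0\in\mathcal L$ and iterate, using $\varepsilon2^{-j}$ at step $j\ge1$. We obtain
$$I=\sum_{j\le J}S^{(j)}+G^{(J)}+\sum_{j\le J}R^{(j)},\qquad\sum_j\|R^{(j)}\|\le\varepsilon,\qquad\tau(G^{(J)})\to0.$$
The operators $\sum_{j\le J}S^{(j)}$ and $G^{(J)}$ are positive, so each has norm at most $1+\varepsilon$. Since $\tau(G^{(J)})\to0$, it follows that $G^{(J)}\to0$ weakly. Hence $\|I-\sum_jS^{(j)}\|\le\varepsilon$.

By (F2) and the closedness of $\mathcal F$, we get $I\in\mathcal F$. By (F3), this completes the proof of Theorem A. ∎

## 6. Obstructions

This section does not use $(*)$. The next lemma is a general form of the mechanism found in [PLT, FSW]. As above, $\chi_L=\chi\circ\pi_L\in L^2(D^L)$.

**Lemma 9.** *Suppose that $\mu$ has a Fourier frame with bounds $C_1,C_2$. For each $L\ge1$ there is a finite positive measure $\omega$ on $\hat\Gamma$, concentrated on $\{1\}\cup\{\chi:\mathbb E\chi_L=0\}$, such that*
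$$C_1\|f\|^2\le\int|\langle f,\chi_L\rangle|^2\,d\omega(\chi)\le C_2\|f\|^2\qquad(f\in L^2(D^L)).\tag{8}$$

*Proof.* Let $m_D(\xi)=N^{-1}\sum_{a\in D}e_\xi(a)$. Let $[\xi]$ denote the unit point mass at $e_\xi|_\Gamma$. Put
$$\omega_n=\sum_{\lambda\in\Lambda}\ \prod_{k\ge0,\ k\notin[n,n+L)}|m_D(\rho^k\lambda)|^2\;[\rho^n\lambda].$$
The frame inequality for the function $f(x_n,\dots,x_{n+L-1})$ is exactly (8) for $\omega_n$. Taking $f$ to be the indicator of a point shows that $\omega_n$ has mass at most $C_2N^L$.

Since $\hat\Gamma$ is compact and metrizable, a subsequence of $(\omega_n)$ converges weakly to a measure $\omega$ satisfying (8). Moreover,
$$|\mathbb E\chi_L|^2\,\omega_n=\sum_\lambda|\hat\mu(\lambda)|^2\,[\rho^n\lambda].$$
Since $\sum_\lambda|\hat\mu(\lambda)|^2\le C_2$, the right side converges weakly to a multiple of the point mass at the trivial character. So $|\mathbb E\chi_L|^2\omega$ is concentrated there. ∎

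### Necessity in Theorem C

Take $L=1$. A mean-zero function on $D$ that is orthogonal to all mean-zero characters makes the integral in (8) vanish. It must therefore be zero, which is (Z). ∎

### Proof of Theorem E(i)

The square of a real quadratic unit has norm $1$ and some trace $t\in\mathbb Z$. The sixth power of the unit then has the even trace $t^3-3t$. So there is $m\ge1$ with $\rho^m+\rho^{-m}\in2\mathbb Z$. By the recurrence for traces, $\rho^{jm}+\rho^{-jm}\in2\mathbb Z$ for every integer $j$.

Suppose that a Fourier frame exists. Fix $J$, and let
$$S=\{m(2^J+2^i):0\le i<J\}.$$
For distinct $i,k\in S$, the integer $2k-i$ is positive and does not lie in $S$. Take $L>2\max S$, and let $\omega$ be given by Lemma 9 with $\Gamma=\mathbb Z[\rho]$.

Write $z_i=\chi(\rho^i)$, $r_i=(-1)^{x_i}$, $w_T=\prod_{i\in T}r_i$ and $H_k=\{\chi:z_k=-1\}$. Then
$$\langle\chi_L,w_T\rangle=2^{-L}\prod_{i\in T}(1-z_i)\prod_{i<L,\ i\notin T}(1+z_i).$$
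The measure $\omega$ is concentrated on $\{1\}\cup\bigcup_{k<L}H_k$. The function $\langle\chi_L,w_S\rangle$ vanishes at $\chi=1$ and on each $H_k$ with $k\notin S$. Hence
$$C_1\le\sum_{k\in S}\int_{H_k}|\langle\chi_L,w_S\rangle|^2\,d\omega.\tag{9}$$

Fix $k\in S$ and $\chi\in H_k$. For $i\in S\setminus\{k\}$ we have $\rho^i+\rho^{2k-i}\in2\rho^k\mathbb Z$, so $z_{2k-i}=\bar z_i$. For $|z|=1$,
$$(1-z)(1+\bar z)=-(1+z)(1-\bar z).$$
So replacing $r_i$ by $r_{2k-i}$ only changes the sign of the inner product. Therefore the function
$$f_k=r_k\prod_{i\in S\setminus\{k\}}(r_i-r_{2k-i})$$
satisfies $\langle\chi_L,f_k\rangle=2^{J-1}\langle\chi_L,w_S\rangle$ on $H_k$. On the other hand, $\|f_k\|^2=2^{J-1}$.

By (8), each integral in (9) is at most $2^{1-J}C_2$. Thus $C_1\le J2^{1-J}C_2$ for every $J$, which is impossible. ∎

## 7. What remains open

The frames obtained here are not explicit, since the proofs use Hahn–Banach and the sampling theorem. For the Cantor measures $\mu_\rho$, the undecided cases are those in which $1/\rho>2$ is an algebraic integer of odd norm covered by neither [FSW] nor Theorem E.

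## References

[Ar] W. Arveson, Notes on extensions of C\*-algebras, *Duke Math. J.* 44 (1977).

[Da] X.-R. Dai, When does a Bernoulli convolution admit a spectrum?, *Adv. Math.* 231 (2012).

[DHL] X.-R. Dai, X.-G. He, K.-S. Lau, On spectral N-Bernoulli measures, *Adv. Math.* 259 (2014).

[DHS] D. Dutkay, D. Han, Q. Sun, On the spectra of a Cantor measure, *Adv. Math.* 221 (2009).

[DL] D. Dutkay, C.-K. Lai, Uniformity of measures with Fourier frames, *Adv. Math.* 252 (2014).

[EKM] M. Elekes, T. Keleti, A. Máthé, Self-similar and self-affine sets: measure of the intersection of two copies, *Ergodic Theory Dynam. Systems* 30 (2010).

[FS] D. Freeman, D. Speegle, The discretization problem for continuous frames, *Adv. Math.* 345 (2019).

[FSW] X.-Y. Fu, Z.-J. Song, W.-J. Wang, A Walsh-quotient obstruction for Fourier frames on odd reciprocal-power Bernoulli convolutions, arXiv:2607.10547.

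[FW] Fu and Wang, Nonexistence of frame measures for separated uniform consecutive-digit Bernoulli convolutions, arXiv:2608.19676.

[HLL] X.-G. He, C.-K. Lai, K.-S. Lau, Exponential spectra in $L^2(\mu)$, *Appl. Comput. Harmon. Anal.* 34 (2013).

[Hu] J. Hutchinson, Fractals and self-similarity, *Indiana Univ. Math. J.* 30 (1981).

[JP] P. Jorgensen, S. Pedersen, Dense analytic subspaces in fractal $L^2$-spaces, *J. Anal. Math.* 75 (1998).

[LaW] C.-K. Lai, Y. Wang, Non-spectral fractal measures with Fourier frames, *J. Fractal Geom.* 4 (2017).

[Lu] Z.-Y. Lu, Integer reciprocal contraction ratios of self-similar spectral measures, arXiv:2611.38773.

[LW] J.-C. Liu, J.-J. Wang, A class of spectral measures with $m$-alternate contraction ratios in $\mathbb R$, arXiv:2510.27322.

[PLT] J. de Dios Pont, L. Liehr, M. Taylor, Cantor measures with odd base do not admit Fourier frames, arXiv:2607.08656.

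[St] R. Strichartz, Mock Fourier series and transforms associated with certain Cantor measures, *J. Anal. Math.* 81 (2000).

[WT] Z. Wang, W. Tang, Entropy and frame measures for self-similar measures, arXiv:2611.09190.

[Wu] H.-H. Wu, Spectral self-similar measures with alternate contraction ratios and consecutive digits, *Adv. Math.* 443 (2024), 109585.
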